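\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Tor}{\operatorname{Tor}}

\title{\bf Linear inequalities for the face numbers\\ of flag complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two results on flag simplicial complexes are proved. The first concerns those which remain Cohen--Macaulay over $\FF_2$, of the same dimension, when the vertices of any one face are deleted. The lower half of the $h$-vector of such a complex is $\gamma$-nonnegative, and this leads to a description of all homogeneous linear inequalities valid for these $h$-vectors. The class contains the flag homology spheres over $\FF_2$ and the order complexes of geometric lattices. The second result is the flag upper bound conjecture for five-dimensional manifolds, with no restriction on the number of vertices.
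\end{abstract}

\section{Introduction}

A finite simplicial complex is \emph{flag} if it is the clique complex of its graph. Athanasiadis \cite{Ath} showed that $h_i(\Delta)\ge\binom di$ for every doubly Cohen--Macaulay flag complex $\Delta$ of dimension $d-1$. This determines the smallest $h$-vector in the class, but it does not compare the entries of a given $h$-vector with one another. Our main aim is to find such comparisons.

For any $(d-1)$-dimensional complex $\Delta$, set $r=\lfloor d/2\rfloor$ and define integers $\gamma_0(\Delta),\dots,\gamma_r(\Delta)$ by
\begin{equation}\label{eq:gamma}
h_\Delta(x)\ \equiv\ \sum_{k=0}^{r}\gamma_k(\Delta)\,x^k(1+x)^{d-2k}\pmod{x^{r+1}}.
\end{equation}
For a homology sphere the two sides are equal and the $\gamma_k$ form the usual $\gamma$-vector. Gal \cite{Ga} conjectured that it is nonnegative in the flag case, strengthening a conjecture of Charney and Davis \cite{CD}. The main cases in the literature are those of dimension at most four \cite{DO,Ga} and of barycentric subdivisions \cite{Ka}; see \cite{NZ} for recent bounds.

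Our first result shows that nonnegativity requires neither the symmetry of the $h$-vector nor a manifold structure. Write $\Delta/\tau$ for the link of a face $\tau$, and $\Delta\sm\sigma$ for the complex obtained by deleting all vertices of $\sigma$.

\begin{theorem}\label{thm:main}
Let $\Delta$ be a flag complex of dimension $d-1$ and let $1\le k\le d/2$. Suppose that for all $\tau\in\Delta$ and $\sigma\in\Delta/\tau$, empty faces included,
\begin{equation}\label{eq:hyp}
\widetilde H^i\big((\Delta/\tau)\sm\sigma;\FF_2\big)=0\qquad\text{for } i<\min\{2k-2,\ d-1-|\tau|\}.
\end{equation}
Then $\gamma_k(\Delta)\ge0$. In particular, this holds if $\Delta$ is $2k$-Cohen--Macaulay over $\FF_2$.
\end{theorem}

This is a flag analogue of the theorem of Murai and Terai \cite{MT} that Serre's conditions force an initial segment of the $h$-vector to be nonnegative.

Call $\Delta$ \emph{strongly doubly Cohen--Macaulay} if $\Delta\sm\sigma$ is Cohen--Macaulay over $\FF_2$ and has the dimension of $\Delta$, for every face $\sigma$. Homology spheres over $\FF_2$ which are flag have this property (Lemma \ref{lem:classes}), and so do order complexes of proper parts of geometric lattices \cite{Ba}. For this class we obtain a complete list of linear inequalities.

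\begin{theorem}\label{thm:cone}
The closed convex cone generated by the $h$-vectors of the strongly doubly Cohen--Macaulay flag complexes of dimension $d-1$ is the simplicial cone defined by
\[
\gamma_k\ge0\quad(0\le k\le d/2),\qquad h_{d-i}\ge h_i\quad(0\le i<d/2).
\]
\end{theorem}

The second family of inequalities is known \cite{APP,LS}. For homology spheres over $\FF_2$, the first family specializes to the conjectures of Gal and of Charney and Davis. It can fail for flag complexes which are only doubly Cohen--Macaulay (Example \ref{ex:glue}).

Our last result concerns upper bounds. The flag upper bound conjecture \cite{LN,NP} asserts that, among flag spheres of dimension $2r-1$ with $n$ vertices, every face number is maximized by the join $J_r(n)$ of $r$ cycles whose lengths differ by at most one. Adamaszek and Hladk\'y \cite{AH} proved this for manifolds with $n$ large. Zheng \cite{Zh} proved it in dimension three, and for edges in dimension five.

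\begin{theorem}\label{thm:ubt}
If $\Delta$ is a connected flag homology manifold of dimension five over any field, with $n$ vertices, then $f_i(\Delta)\le f_i(J_3(n))$ for all $i$.
\end{theorem}

These results fall short of a characterization of the face numbers of flag spheres. We do not prove the nonlinear inequalities conjectured by Nevo and Petersen \cite{NP}, or the upper bound conjecture in higher dimensions. The proof of Theorem \ref{thm:main} needs characteristic two.

Section \ref{sec:pre} collects background. Section \ref{sec:van} proves a vanishing theorem for right-angled Coxeter groups. The use of these groups goes back to \cite{CD,DO}, and their homology over skew fields of characteristic two is studied in \cite{AOS}. Section \ref{sec:low} deduces Theorems \ref{thm:main} and \ref{thm:cone} by the method of Eisenbud and Schreyer \cite{ES} from Boij--S\"oderberg theory. Section \ref{sec:up}, which is independent of these two sections, proves Theorem \ref{thm:ubt}.

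\section{Preliminaries}\label{sec:pre}

Throughout, $\KK$ is the algebraic closure of $\FF_2$. Unlabelled tensor products are taken over $\KK$.

\medskip
\textbf{Simplicial complexes}. For $\Delta$ of dimension $d-1$ we write
\[
f_\Delta(u)=\sum_{\sigma\in\Delta}u^{|\sigma|}=(1+u)^d\,h_\Delta\Big(\frac u{1+u}\Big),
\]
and $f_i(\Delta)$ for the number of $i$-dimensional faces. A \emph{homology sphere} is a complex in which the link of every face, including the empty one, has the homology of a sphere of the dimension of that link. For a \emph{homology manifold} the empty face is exempt. A complex is \emph{$m$-Cohen--Macaulay} if deleting fewer than $m$ vertices always leaves a Cohen--Macaulay complex of the same dimension. This property passes to links. Links in a flag complex are induced subcomplexes, hence flag.

\begin{lemma}\label{lem:classes}
Let $\Delta$ be a flag complex of dimension $d-1$, and work over $\FF_2$.
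\begin{itemize}
\item[{\rm(i)}] $\Delta$ is strongly doubly Cohen--Macaulay if and only if \eqref{eq:hyp} holds for all positive integers $k$.
\item[{\rm(ii)}] If $\Delta$ is a homology sphere, then it is strongly doubly Cohen--Macaulay.
\item[{\rm(iii)}] If $\Delta$ is $2k$-Cohen--Macaulay, then \eqref{eq:hyp} holds.
\end{itemize}
\end{lemma}

\begin{proof}
For a face $\sigma$ of $\Delta$, the link of $\tau$ in $\Delta\sm\sigma$ is $(\Delta/\tau)\sm\sigma'$, where $\sigma'$ consists of the vertices of $\sigma$ lying in $\Delta/\tau$. By flagness $\sigma'$ is a face of $\Delta/\tau$. Thus (i) is Reisner's criterion. Part (ii) follows, since deleting a nonempty face from a homology sphere leaves an acyclic complex, by Alexander duality.

For (iii), put $L=\Delta/\tau$ and $e=d-|\tau|$. If $|\sigma|<2k$, then $L\sm\sigma$ is Cohen--Macaulay of dimension $e-1$. Otherwise, first delete $2k-1$ vertices of $\sigma$, which leaves a face ring of depth $e$. Deleting one vertex lowers the depth by at most one, because the kernel of the map of face rings is the face ring of the closed star of that vertex. Since $|\sigma|\le e$, the face ring of $L\sm\sigma$ has depth at least $2k-1$. Hence $\widetilde H^i(L\sm\sigma)=0$ for $i<2k-2$.
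\end{proof}

\textbf{Coxeter groups}. For a flag complex $L$, the group $W_L$ is generated by involutions $s_v$, one for each vertex, with $s_u$ and $s_v$ commuting when $\{u,v\}\in L$. An induced subcomplex gives a subgroup which is a retract of $W_L$. A face $\sigma$ gives a subgroup $W_\sigma\cong(\mathbb Z/2)^{\sigma}$. We write $G_L$ for the kernel of the map from $W_L$ onto the elementary abelian $2$-group with basis the vertices of $L$.

The \emph{Davis complex} $\Sigma_L$ is a contractible cube complex with one $|\sigma|$-cube for each coset of each $W_\sigma$. The group $G_L$ acts on it freely, with finite quotient. We will use Davis's formula \cite[Theorem 8.5.1]{Da}
\begin{equation}\label{eq:davis}
H^q_c(\Sigma_L;\KK)\ \cong\ \bigoplus_{w\in W_L}\widetilde H^{q-1}\big(L\sm \operatorname{In}(w);\KK\big),
\end{equation}
where the descent set $\operatorname{In}(w)$ is a face of $L$.

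\medskip
\textbf{Crossed products}. Let $T=E*F$ be a crossed product of a division ring $E$ with a free group $F$. We need three known facts.
\begin{itemize}
\item[(a)] $T$ is a free ideal ring, hence hereditary. It embeds in a division ring $U(T)$, its universal field of fractions, obtained by inverting all full matrices \cite[Chapter 7]{Co}. Automorphisms and anti-automorphisms of $T$ therefore extend uniquely to $U(T)$.
\item[(b)] $\Tor_1^T(U(T),U(T))=0$, as for every universal localization \cite[Theorems 4.7 and 4.8]{Sc}.
\item[(c)] For any bi-invariant order on $F$, the ring $U(T)$ is the division subring generated by $T$ in the Malcev--Neumann division ring $E((F))$ of series with well-ordered support. This follows from theorems of Hughes and Lewin; see \cite[Theorems 2.11 and 2.12]{LL} for crossed products.
\end{itemize}

\section{A vanishing theorem}\label{sec:van}

We begin with a consequence of Steenrod's cup-$i$ products \cite{St}. It is the identity $Sq^0=\mathrm{id}$, used with local coefficients.

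\begin{lemma}\label{lem:sq}
Let $X$ be a connected simplicial complex and $A$ a local system of $\KK$-vector spaces on $X$. If $H^q(X;A\otimes A)=0$ for $q\le 2p$, then $H^q(X;A)=0$ for $q\le p$.
\end{lemma}

\begin{proof}
By induction on $p$ we may assume that $H^q(X;A)=0$ for $q<p$. Let $\iota$ exchange the two factors of $A\otimes A$, and call the $\iota$-invariant tensors symmetric. Since $\KK$ is perfect of characteristic two, $a\mapsto a\otimes a$ induces an additive bijection from $A$ to the symmetric tensors modulo the image of $1+\iota$. Its inverse gives a map $\nabla$ from symmetric cochains to $A$-valued cochains. This map commutes with the coboundary $\delta$, and its kernel is the image of $1+\iota$.

Let $a\in C^p(X;A)$ be a cocycle and order the vertices of $X$. Steenrod's formulas, applied on the universal cover, define cochains $\eta_i=a\cup_i a\in C^{2p-i}(X;A\otimes A)$. With $\eta_{-1}=0$, they satisfy
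\[
\delta\eta_i=(1+\iota)\eta_{i-1},\qquad \eta_p(s)=a(s)\otimes a(s),\qquad \eta_i=0\ \text{ for } i>p.
\]
Starting from $\xi_{-1}=0$, choose successively $\xi_i\in C^{2p-1-i}(X;A\otimes A)$ such that
\begin{equation}\label{eq:xi}
\delta\xi_i=\eta_i+(1+\iota)\xi_{i-1}.
\end{equation}
This is possible because the right-hand side is a cocycle of degree at most $2p$. For reasons of degree, $\xi_i=0$ when $i\ge2p$.

Suppose that the largest index $i$ with $\xi_i\ne0$ exceeds $p$. By \eqref{eq:xi} for $i+1$, the cochain $\xi_i$ is symmetric. By \eqref{eq:xi} for $i$, the cochain $\nabla\xi_i$ is a cocycle. Its degree is less than $p$, so $\nabla\xi_i=\delta b$ for some $b$. Let $\beta(s)=b(s)\otimes b(s)$. Then $\xi_i+\delta\beta=(1+\iota)\omega$ for some $\omega$. Replacing $\xi_i$ by $0$ and $\xi_{i-1}$ by $\xi_{i-1}+\delta\omega$ preserves all the equations \eqref{eq:xi}.

We may therefore assume that $\xi_i=0$ for all $i>p$. Then $\xi_p$ is symmetric, and applying $\nabla$ to \eqref{eq:xi} for $i=p$ gives $a=\delta\nabla\xi_p$.
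\end{proof}

Now fix a flag complex $\Delta$ with vertex set $V$ of size $n$, and put $W=W_\Delta$ and $G=G_\Delta$. The use of series in the next proof follows an argument of Jaikin-Zapirain and Linton \cite{JL}.

\begin{lemma}\label{lem:D}
There is a division ring $D\supseteq\KK G$, with $\KK$ central, such that:
\begin{itemize}
\item[{\rm(i)}] inversion in $G$ extends to a $\KK$-linear anti-automorphism of $D$;
\item[{\rm(ii)}] for every subgroup $H\subseteq G$ and every left $\KK H$-module $\Omega$, we have $\Tor_i^{\KK H}(D,\Omega\otimes D)=0$ for $i\ge1$, where $H$ acts diagonally on $\Omega\otimes D$.
\end{itemize}
\end{lemma}

\begin{proof}
Order $V$, let $W^j$ be generated by the first $j$ generators, and let $G_{n-j}$ be the intersection of $G$ with the kernel of the retraction $W\to W^j$. This gives normal subgroups $1=G_0\subseteq\dots\subseteq G_n=G$.

The quotients of this series are free. Indeed, $W^j$ is the amalgam of $W^{j-1}$ and $W'\times\mathbb Z/2$ over $W'$, where $W'$ corresponds to the earlier neighbors of the $j$th vertex. The group $G_{n-j+1}/G_{n-j}$ embeds in $W^j$ as a normal subgroup which meets both factors trivially. It therefore acts freely on the Bass--Serre tree.

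Set $D_0=\KK$. Suppose that $D_j$ is a division ring generated by $\KK G_j$, to which inversion and conjugation by $G$ have been extended. Then $D_j\otimes_{\KK G_j}\KK G_{j+1}$ is a crossed product $D_j*(G_{j+1}/G_j)$. Let $D_{j+1}$ be its universal field of fractions. By (a), inversion and conjugation extend to $D_{j+1}$. The ring $D=D_n$ satisfies (i).

For (ii), apply the same construction to the groups $H_j=H\cap G_j$. This gives division rings $E_j$, and by (c) they embed successively in the $D_j$. Since $D$ is free over $E_n$ on both sides, it suffices to prove by induction on $j$ that
\[
\Tor_i^{\KK H_j}(E_j,\Omega\otimes E_j)=0\qquad\text{for } i\ge1.
\]
This is clear for $j=0$. Assume it for $j$, and write $F=H_{j+1}/H_j$, $T=E_j*F$ and $E'=U(T)=E_{j+1}$. Consider the $E_j$-bimodule $\Omega_j=E_j\otimes_{\KK H_j}(\Omega\otimes E_j)$. An element $g\in H_{j+1}$ acts on it by
\[
{}^g(e\otimes\omega\otimes e')=geg^{-1}\otimes g\omega\otimes ge'g^{-1}.
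\]
We have $\Tor_i^{\KK H_{j+1}}(T,\Omega\otimes E')=\Tor_i^{\KK H_j}(E_j,\Omega\otimes E')$. This vanishes for $i\ge1$ and equals $P=\Omega_j\otimes_{E_j}E'$ for $i=0$. Consequently
\[
\Tor_i^{\KK H_{j+1}}(E',\Omega\otimes E')=\Tor_i^T(E',P).
\]
Here $E_j$ acts on $P$ through $\Omega_j$, and $g(x\otimes e')={}^gx\otimes ge'$.

Choose lifts $\bar f\in H_{j+1}$ of the elements $f\in F$. By (c), $P$ embeds in the space $\widehat P$ of series $\sum_h x_h\otimes\bar h$ with $x_h\in\Omega_j$ and well-ordered support in $F$. The action of $T$ extends to an action of $E_j((F))$ on $\widehat P$, given by
\[
\Big(\sum_f e_f\bar f\Big)\Big(\sum_h x_h\otimes\bar h\Big)=\sum_{f,h}e_f\,{}^{\bar f}x_h\otimes\bar f\bar h,
\]
since each coefficient on the right is a finite sum. Thus $\widehat P$ is a vector space over $E'$, and $\Tor_1^T(E',\widehat P)=0$ by (b). As $T$ is hereditary, the higher Tor groups vanish and $\Tor_1^T(E',P)$ injects into $\Tor_1^T(E',\widehat P)$. This completes the induction.
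\end{proof}

Let $M=\KK W\otimes_{\KK G}D$. It is a left $W$-module and a right vector space over $D$ of dimension $2^n$. For $\rho\in\Delta$ set
\[
M_\rho=\prod_{v\in\rho}(1+s_v)\,M .
\]
Since $W_\rho\cap G=1$, we have $\dim_DM_\rho=2^{n-|\rho|}$. Clearly $M_\rho\subseteq M_{\rho'}$ when $\rho'\subseteq\rho$. For $\tau\in\Delta$, define a chain complex by
\[
C_i(\tau)=\bigoplus_{\sigma\in\Delta/\tau,\ |\sigma|=i}M_{\tau\cup\sigma},
\]
with differential the sum of these inclusions.

\begin{proposition}\label{prop:van}
Let $L=\Delta/\tau$. If $\widetilde H^i(L\sm\sigma;\FF_2)=0$ for all $\sigma\in L$ and all $i<2p$, then $H_p(C(\tau))=0$.
\end{proposition}

\begin{proof}
Put $H=G_L$ and $X=\Sigma_L/H$. The subgroup $W_\tau\times W_L$ meets $G$ in $H$. By Mackey's formula, the $W_L$-module $M_\tau$ is a direct sum of modules $\KK W_L\otimes_{\KK H}D^w$. Here $w\in W$, and $D^w$ denotes $D$ with $h\in H$ acting as $w^{-1}hw$.

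In particular $M_\tau$ is free over $\KK W_\sigma$ for $\sigma\in L$. Hence multiplication by $\prod_{v\in\sigma}(1+s_v)$ identifies its $W_\sigma$-coinvariants with $M_{\tau\cup\sigma}$. Two opposite facets of a cube of $\Sigma_L$ differ by a generator $s_v$, so this identifies $C_*(\Sigma_L)\otimes_{\KK W_L}M_\tau$ with $C(\tau)$. Thus $H_p(C(\tau))$ is a direct sum of groups $H_p(X;D^w)$. Lemma \ref{lem:D} applies to every subgroup $w^{-1}Hw$, so it suffices to treat $w=1$.

The compactly supported cochains $C^*$ of $\Sigma_L$ form a complex of finitely generated free $\KK H$-modules. By \eqref{eq:davis} it is exact in degrees at most $2p$. Therefore $0\to C^0\to\dots\to C^{2p+1}$ is a free resolution of the cokernel $\Omega$ of its last map. For $q\le2p$ we obtain
\[
H^q(X;D\otimes D)=\Tor_{2p+1-q}^{\KK H}(\Omega,D\otimes D)\cong\Tor_{2p+1-q}^{\KK H}(D,\Omega\otimes D)=0.
\]
For the isomorphism, note that both sides are the homology of $H$ with coefficients in $\Omega\otimes D\otimes D$, where Lemma \ref{lem:D}(i) converts left multiplication on one factor into right multiplication. The vanishing is Lemma \ref{lem:D}(ii).

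Lemma \ref{lem:sq}, applied to a triangulation of $X$, now gives $H^p(X;D)=0$. By Lemma \ref{lem:D}(i) again, this group is isomorphic to the dual of the $D$-vector space $H_p(X;D)$.
\end{proof}

\section{Lower bounds for the $h$-vector}\label{sec:low}

We keep the notation of Section \ref{sec:van}. The idea is to realize a positive multiple of $\gamma_k(\Delta)$ as the dimension of a space of sections of a sheaf.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The last assertion follows from the first and Lemma \ref{lem:classes}(iii). We prove the first in three steps.

\smallskip
\emph{Step 1: a free resolution.} Let $S=\KK[\lambda_v:v\in V]$ and $\lambda_\rho=\prod_{v\in\rho}\lambda_v$. Inside the Laurent polynomials with coefficients in $M$, consider the $\mathbb Z^V$-graded $D\otimes S$-module
\[
N=\sum_{\rho\in\Delta}M_\rho\otimes\lambda_\rho^{-1}S .
\]
Its component of degree $\alpha$ is $M_\rho$ if all $\alpha_v\ge-1$ and $\rho=\{v:\alpha_v=-1\}$ is a face. All other components are zero. Filtering by the number of poles, we see that $N$ has a filtration with factors
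\begin{equation}\label{eq:factors}
M_\rho\otimes\big(S/(\lambda_v:v\in\rho)\big)(|\rho|),\qquad\rho\in\Delta .
\end{equation}

We compute $\Tor^S(N,\KK)$ from the Koszul complex. In a degree $\alpha$ with some $\alpha_v\ge1$, this complex is the cone of an isomorphism, namely multiplication by $\lambda_v$. In the degree which is $-1$ on a face $\tau$ and $0$ elsewhere, it is $C(\tau)$. In all remaining degrees it is zero. Hence the minimal graded free resolution of $N$ over $D\otimes S$ has terms
\[
F_i=\bigoplus_{e=0}^dB_{i,e}\otimes S(d-e),\qquad B_{i,e}=\bigoplus_{\tau\in\Delta,\ |\tau|=d-e}H_i(C(\tau)).
\]
If $i<k$ and $2i<e$, then $2i\le\min\{2k-2,e-1\}$, so \eqref{eq:hyp} and Proposition \ref{prop:van} give $B_{i,e}=0$. In other words,
\begin{equation}\label{eq:shape}
B_{i,e}\neq0\quad\Longrightarrow\quad i\ge\min\{k,\lceil e/2\rceil\}.
\end{equation}

\smallskip
\emph{Step 2: a sheaf without higher cohomology.} Let $Y=(\PP^1_\KK)^k$, write $\cO(1)=\cO(1,\dots,1)$, and set
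\[
\cL=\cO(-1,1,3,\dots,2k-3).
\]
Choose sections of $\cO(1)$, indexed by $V$, such that for $j\le k$ any $j$ of them vanish in codimension $j$, and any $k+1$ have no common zero. Since $n\ge d\ge k+1$, they define a morphism $\varphi:Y\to\PP^{n-1}$. Put $\cF=\varphi^*\widetilde N\otimes\cL(-d)$. The cohomology groups of $\cF$ are vector spaces over $D$.

By the choice of sections, the Koszul resolutions of the modules \eqref{eq:factors} remain resolutions after pulling back to $Y$. Thus the higher derived pullbacks of $\widetilde N$ vanish, and $\cF$ has a finite resolution whose $i$th term is $\bigoplus_eB_{i,e}\otimes\cL(-e)$.

On the $j$th factor of $Y$, the bundle $\cL(-e)$ has degree $2j-3-e$. This is at most $-2$ exactly when $j\le\lceil e/2\rceil$. The K\"unneth formula gives
\[
H^q(Y,\cL(-e))=0\ \text{ for } q>\min\{k,\lceil e/2\rceil\},\qquad \chi(\cL(-e))=\prod_{j=0}^{k-1}(2j-e).
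\]
By \eqref{eq:shape}, the $i$th term of the resolution has no cohomology above degree $i$. It follows that $H^q(Y,\cF)=0$ for $q>0$, and so
\begin{equation}\label{eq:h0}
\dim_DH^0(Y,\cF)=\sum_{i,e}(-1)^i\dim_DB_{i,e}\,\prod_{j=0}^{k-1}(2j-e).
\end{equation}

\smallskip
\emph{Step 3: the Euler characteristic.} Let $B(t)=\sum_{i,e}(-1)^i\dim_DB_{i,e}\,t^e$. Computing the Hilbert series of $N$ from the resolution and from \eqref{eq:factors}, we find
\[
2^{-n}B(t)=t^df_\Delta\Big(\frac{1-t}{2t}\Big)=\Big(\frac{1+t}2\Big)^dh_\Delta\Big(\frac{1-t}{1+t}\Big).
\]
By \eqref{eq:gamma}, near $t=1$ this equals
\[
\sum_{j=0}^r\gamma_j(\Delta)\Big(\frac{1-t^2}4\Big)^j+O\big((1-t)^{r+1}\big).
\]
The right-hand side of \eqref{eq:h0} is $(-2)^k$ times the $k$th derivative of $B(\sqrt x)$ at $x=1$. Since $k\le r$, we conclude that
\[
\dim_DH^0(Y,\cF)=2^{n-k}\,k!\,\gamma_k(\Delta).
\]
In particular, $\gamma_k(\Delta)\ge0$.
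\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
The inequalities $\gamma_k\ge0$ hold by Theorem \ref{thm:main} and Lemma \ref{lem:classes}(i). The inequalities $h_{d-i}\ge h_i$ hold for every complex which is doubly Cohen--Macaulay in characteristic two \cite{APP,LS}. Since
\[
h_\Delta(x)=\sum_{k\le d/2}\gamma_k\,x^k(1+x)^{d-2k}+\sum_{i<d/2}(h_{d-i}-h_i)\,x^{d-i},
\]
the cone defined by these inequalities is generated by the polynomials $x^k(1+x)^{d-2k}$ and $x^{d-i}$. It remains to approximate each generator.

Our class is closed under joins. It contains the cycles of length $m\ge4$ and the sets of $m\ge2$ isolated points, whose $h$-polynomials are $1+(m-2)x+x^2$ and $1+(m-1)x$. Let $m\to\infty$ and rescale. The join of $k$ cycles of length $m$ with $d-2k$ two-point sets then gives $x^k(1+x)^{d-2k}$. The join of $i$ such cycles with $d-2i$ sets of $m$ points gives $x^{d-i}$.
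\end{proof}

\begin{example}\label{ex:glue}
Identify two copies of the boundary of the $d$-dimensional cross-polytope along a facet, keeping that facet. The resulting complex is flag and doubly Cohen--Macaulay, with $h$-polynomial $2(1+x)^d-1$. For $d\ge4$ it has $\gamma_1=d$ and $\gamma_2=-d(d-3)/2<0$. Deleting the common facet disconnects it, so \eqref{eq:hyp} fails for $k=2$.
\end{example}

\begin{remark}
It was conjectured in \cite{Ath} that a doubly Cohen--Macaulay flag complex with $h_i=\binom di$ for some $1\le i\le d-1$ is the boundary of the cross-polytope. This holds over any field. The case $d=2$ is clear. The proof in \cite{Ath} gives $h_i(\Delta)\ge h_i(\Delta/u)+h_{i-1}(\Delta/v)$ for nonadjacent vertices $u,v$, and every vertex has a non-neighbor. So every vertex link attains the lower bound in both degrees $i-1$ and $i$. For $d\ge3$, induction shows that all vertex links are boundaries of cross-polytopes. The same is then true of $\Delta$ by \cite[Lemma 3.1]{Zh}.
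\end{remark}

\section{Upper bounds in dimension five}\label{sec:up}

In this section the field is arbitrary, and we put $y=u(1+u)$. The proof combines a count in the style of Zykov's proof of Tur\'an's theorem with the following observation of Gal \cite{Ga}, whose short proof we recall.

\begin{lemma}\label{lem:four}
If $L$ is a flag homology $4$-sphere, then
\[
f_L(u)=(1+2u)(1+\beta_1y+\beta_2y^2),\qquad\text{with }\ \beta_2\le\beta_1^2/4 .
\]
\end{lemma}

\begin{proof}
The form of $f_L$ expresses the Dehn--Sommerville relations. Since $L$ has at least ten vertices \cite[Proposition 2.2]{Ath}, we have $\beta_1\ge8$. By the Cartier--Foata formula, $1/f_L(-t)$ has nonnegative Taylor coefficients. Pringsheim's theorem then shows that some zero of $f_L$ of least modulus is real.

If $\beta_1^2<4\beta_2$, the only real zero is $-1/2$, so all five zeros have modulus at least $1/2$. Their product has modulus $1/(2\beta_2)$. This gives $4\beta_2\le64\le\beta_1^2$, a contradiction.
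\end{proof}

\begin{lemma}\label{lem:conn}
In a connected flag homology manifold $\Delta$ of positive dimension, the non-neighbors of any vertex $v$ induce a nonempty connected subgraph.
\end{lemma}

\begin{proof}
We use induction on the dimension, the case of a cycle being clear. Let $R$ be the set of non-neighbors of $v$. For each vertex $w$ of $\Delta/v$, the set $R_w$ of elements of $R$ adjacent to $w$ is nonempty and connected, by induction applied to $\Delta/w$. If $\{w,w'\}$ is an edge of $\Delta/v$, then $R_w\cap R_{w'}\neq\varnothing$, because the flag homology sphere $\Delta/\{w,w'\}$ is not a cone with apex $v$. As $\Delta/v$ is connected, all the sets $R_w$ lie in one component of $R$. As $\Delta$ is connected, every component of $R$ meets some $R_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ubt}]
The Dehn--Sommerville relations hold for homology manifolds of odd dimension, so
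\[
f_\Delta(u)=1+ny+\alpha_2y^2+\alpha_3y^3,\qquad \alpha_2=f_1(\Delta)-n,\quad\alpha_3=f_5(\Delta).
\]
For the join of cycles of lengths $a,b,c$ we have $\alpha_2=ab+bc+ca$ and $\alpha_3=abc$. Over positive integers with sum $n$, both expressions are maximized when the three integers differ by at most one. The powers of $y$ have nonnegative coefficients in $u$. It therefore suffices to bound each of $\alpha_2$ and $\alpha_3$ by the corresponding expression for some positive integers with $a+b+c=n$.

Given a vertex $v$, let $L=\Delta/v$, let $R$ be the set of non-neighbors of $v$, and let $\beta_1,\beta_2$ be as in Lemma \ref{lem:four}. Then $L$ has $\beta_1+2$ vertices, $3\beta_1+\beta_2$ edges and $2\beta_2$ facets. Put
\[
a=\lfloor\beta_1/2\rfloor,\qquad b=\lceil\beta_1/2\rceil,\qquad c=n-\beta_1=|R|+3 .
\]
By Lemma \ref{lem:four}, $\beta_2\le ab$.

To bound $\alpha_3$, choose $v$ in the largest number of facets. By flagness, each of the $\alpha_3-2\beta_2$ facets avoiding $v$ meets $R$. Those which meet $R$ in exactly one vertex correspond bijectively to the facets of $L$, since each facet of $L$ lies in exactly one facet of $\Delta$ avoiding $v$. Counting incidences between $R$ and facets gives
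\[
2(\alpha_3-2\beta_2)-2\beta_2\ \le\ \sum_{w\in R}f_4(\Delta/w)\ \le\ 2\beta_2|R| .
\]
Hence $\alpha_3\le c\beta_2\le abc$.

To bound $\alpha_2$, choose instead $v$ of maximum degree. By Lemma \ref{lem:conn}, the set $R$ spans at least $|R|-1$ edges, and each of these is counted twice in the sum of the degrees of $R$. Therefore
\[
f_1(\Delta)\le(3\beta_1+\beta_2)+(|R|+1)(\beta_1+2)-(|R|-1)=n+\beta_2+c\beta_1 .
\]
Hence $\alpha_2\le ab+bc+ca$, as required.
\end{proof}

Theorem \ref{thm:ubt} does not extend to pseudomanifolds. Let $e_1,e_2$ be unit vectors at an angle of $60^\circ$ generating the triangular lattice. Take the quotient of the triangulated plane by the sublattice spanned by $2e_1+2e_2$ and $4e_1-2e_2$. This sublattice has index $12$, and its nonzero vectors have length greater than $3$. The quotient is thus a flag torus $T$ with $12$ vertices and $24$ triangles. The join $T*T$ is a flag five-dimensional pseudomanifold with $24$ vertices and $576$ facets, whereas $J_3(24)$ has $512$.

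\end{document}
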